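\documentclass[12pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\renewenvironment{proof}{\noindent{\bfseries Proof: }}{\qed\medskip}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\title[Universality of hyperbolic Coxeter groups]{Universality of hyperbolic Coxeter groups: nerves, quasi-isometric embeddings and boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite complex is homotopy equivalent to the nerve of a word hyperbolic right-angled Coxeter group, and that every word hyperbolic group embeds quasi-isometrically in a word hyperbolic right-angled Coxeter group. The Coxeter groups used for the second result have the Menger compacta of all positive dimensions as their Gromov boundaries.
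\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and context}
How complicated can a word hyperbolic Coxeter group be? Danielski, Kapovich and \'Swi\k{a}tkowski \cite{dks} determined which nerves give the Sierpi\'nski curve or the Menger curve as the Gromov boundary. In higher dimensions the first obstacle is to find nerves with prescribed topology at all. By Moussong's theorem \cite{mo}, the right-angled Coxeter group $W_L$ with nerve $L$ is word hyperbolic iff the flag complex $L$ has no {\it square}, that is, no induced cycle of length 4. Such complexes are called {\it flag-no-square}.

In low dimensions this condition is no topological restriction. Every complex of dimension 2 (Dranishnikov \cite{dr}) or 3 (Przytycki and \'Swi\k{a}tkowski \cite{ps}) has a flag-no-square subdivision. In higher dimensions there are obstructions, which go back to Vinberg's theorem \cite{vi} that $\mathbb H^n$ has no cocompact reflection group for $n\ge30$. Neither $S^4$ nor any closed manifold of dimension at least 5 has a flag-no-square triangulation, and hyperbolic Coxeter groups satisfying virtual Poincar\'e duality have bounded dimension \cite{js1,ps}. For this reason the right-angled hyperbolic buildings of Dymara and Osajda \cite{do} yield the Menger compactum $\mu^n$ as a boundary only for $n\le3$.

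Hyperbolic Coxeter groups of arbitrarily large virtual cohomological dimension do exist, by the work of Januszkiewicz and \'Swi\k{a}tkowski \cite{js1,js2}, Haglund \cite{ha} and Osajda \cite{os}. Their constructions provide homology of the nerve in a high degree, but do not prescribe its homotopy type. Recently Italiano, Migliorini and Ng \cite{imn} showed how to make such nerves, and the complements of all their simplices, simply connected. In this paper we show that the above obstructions disappear once nerves are considered up to homotopy, or groups up to quasi-isometric embedding.

\subsection{Results}
Simplicial complexes are finite unless stated otherwise. We identify a simplex with its set of vertices, and we count $\emptyset$ as a simplex. By $L-\sigma$ we denote the full subcomplex spanned by the vertices of $L$ which are not in $\sigma$.

\begin{thm}\label{thm:main}
\leavevmode
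\begin{enumerate}
\item Every finite simplicial complex of dimension $n$ is homotopy equivalent to a flag-no-square complex of dimension at most $n$, and hence to the nerve of a word hyperbolic right-angled Coxeter group.
\item Every word hyperbolic group embeds quasi-isometrically in a word hyperbolic right-angled Coxeter group.
\item Let $n\ge1$. Every word hyperbolic right-angled Coxeter group with nerve of dimension at most $n$ is a special subgroup of a word hyperbolic right-angled Coxeter group $W$ such that $\mathbb H^{n+1}$ embeds quasi-isometrically in $W$ and $\partial W$ is homeomorphic to $\mu^n$.
\end{enumerate}
\end{thm}

Parts 2 and 3 rest on the following extension theorem.

\begin{thm}\label{thm:ext}
Every flag-no-square complex of dimension at most $n$ is a full subcomplex of a flag-no-square complex $L$ of dimension at most $n$ such that $L-\sigma$ is $(n-1)$-connected for every simplex $\sigma$ of $L$.
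\end{thm}

\begin{rems}
\leavevmode
\begin{enumerate}
\item By the results quoted above, homotopy equivalence cannot be replaced with homeomorphism in part 1 of Theorem \ref{thm:main}. To our knowledge, part 1 was previously known only for $n\le3$.
\item The embeddings in parts 2 and 3 multiply distances by a constant, up to a bounded additive error. The dimension $n+1$ in part 3 is the largest possible, since an embedding of $\mathbb H^{m+1}$ in $W$ induces an embedding of $S^m$ in $\partial W$.
\item Suppose that $L$ is not a cone and that all $L-\sigma$ are $(n-1)$-connected. It is shown in Section 3 of \cite{imn} that, for large $r$, the group $W_{L[r]}$ of Subsection \ref{ss:davis} virtually maps onto $\mathbb Z$ with kernel of type $F_n$. This is applied there with $n=2$. The complexes of Theorem \ref{thm:ext} are not cones, since $H^n(L-\sigma)\ne0$ for some $\sigma$ (see Subsection \ref{ss:menger}). So for every $n\ge1$ there is a hyperbolic right-angled Coxeter group of virtual cohomological dimension $n+1$ which virtually fibres with kernel of type $F_n$.
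\end{enumerate}
\end{rems}

\subsection{Plan of the paper}
Section \ref{s:prelim} contains the tools and Section \ref{s:proof} the proofs of the theorems.

Coning off a subcomplex usually creates squares. Subsection \ref{ss:glue} gives a gluing rule which avoids them. In Subsection \ref{ss:pack} we use the pseudomanifolds of \cite{js2} to pack many copies of a given complex into one flag-no-square complex. Packings allow us to kill any given homology class, but at the price of creating new classes. The main point of the paper is a way to make this process end. We use packings a second time, to arrange that the classes created by many fillings all lie in one complex which has fewer simplices than there are fillings. The same fillings then suffice to kill everything they have created.

This idea is carried out in Subsection \ref{ss:homotopy} for part 1 of Theorem \ref{thm:main}, and in Subsection \ref{ss:ext} for Theorem \ref{thm:ext}. The necessary language is set up in Subsections \ref{ss:models} and \ref{ss:h}. In Subsection \ref{ss:davis} we study the Davis complexes of the resulting groups. In Subsections \ref{ss:qi} and \ref{ss:menger} we construct the embeddings and identify the boundaries.

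\section{Preliminaries and preparations}\label{s:prelim}

We abbreviate flag-no-square to {\it fns}. Vertices called nonadjacent are understood to be distinct. The number of simplices of a complex $K$ is denoted by $\#K$.

\subsection{Convex subcomplexes and gluing}\label{ss:glue}

A full subcomplex $A$ of an fns complex $B$ is {\it convex} if for each vertex $x$ of $B$ outside $A$ the neighbours of $x$ in $A$ form a simplex. (This is 3-convexity in the sense of \cite{js2}.) We then call $B$ a {\it convex extension} of $A$. A convex extension of a convex extension of $A$ is a convex extension of $A$.

\begin{lem}\label{lem:glue}
Let $T$ be obtained from an fns complex $B$ by attaching fns complexes $C_i$ along subcomplexes $A_i$ which are full both in $B$ and in $C_i$. Suppose that there are subcomplexes $H_i\subset A_i$ such that
\begin{enumerate}
\item[(a)] any two nonadjacent vertices of $A_i$ with a common neighbour in $C_i-A_i$ lie in $H_i$;
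\item[(b)] each $H_i$ is convex in $B$, and $H_i\cap H_j$ is a simplex for $i\neq j$.
\end{enumerate}
Then $T$ is fns, and $B$ and the $C_i$ are full in $T$. In particular, if each $A_i$ is convex in $C_i$, then $T$ is a convex extension of $B$.
\end{lem}

\begin{proof}
Fullness is clear. A set of pairwise adjacent vertices lies in $B$ or in some $C_i$, so $T$ is flag. A square in $T$ has a vertex $x$ in some $C_i-A_i$. Its two neighbours $a,a'$ in the square lie in $C_i$, so the fourth vertex $z$ does not. Hence $a,a'\in A_i$, and $a,a'\in H_i$ by (a). By convexity of $H_i$ we have $z\notin B$. Thus $z\in C_j-A_j$ with $j\neq i$. Then $a,a'\in H_i\cap H_j$, contrary to (b). For the last assertion take $H_i=\emptyset$.
\end{proof}

The discs in the next lemma are the collared cones of \cite{imn}.

\begin{lem}\label{lem:disc}
A cycle of length $m\ge5$ has a convex extension which is a 2-disc bounded by it.
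\end{lem}

\begin{proof}
Let $a_i$, $i\in\mathbb Z/m$, be the consecutive vertices. Add vertices $b_i$ and $c$, join $b_i$ to $a_i,a_{i+1},b_{i+1},c$, and fill in the triangles. Any two nonadjacent vertices have at most two common neighbours, and if they have two then these are adjacent. So there are no squares. Convexity is clear.
\end{proof}

\subsection{Packings}\label{ss:pack}

The following is the only high-dimensional construction that we borrow.

\begin{prop}[Januszkiewicz and \'Swi\k{a}tkowski \cite{js2}]\label{prop:js}
For every finite set $I$ with $|I|\ge2$ there is a nonempty finite fns complex $\Xi$, with vertices coloured by $I$, such that:
\begin{enumerate}
\item every maximal simplex (chamber) has exactly one vertex of each colour;
\item for each chamber $\omega$ and each $i\in I$, exactly one other chamber $s_i\omega$ contains all the vertices of $\omega$ of colours different from $i$;
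\item there are signs $\varepsilon(\omega)=\pm1$ with $\varepsilon(s_i\omega)=-\varepsilon(\omega)$ for all $\omega$ and $i$.
\end{enumerate}
\end{prop}

These are the orientable 6-large pseudomanifolds of Proposition 19.1 and Corollary 19.2 in \cite{js2}. They are constructed there as developments of simplices of finite groups, which gives the colouring. The sign of a chamber compares its orientation in $\Xi$ with the one given by a fixed ordering of $I$.

\begin{lem}\label{lem:pack}
Let $\Lambda$ be a nonempty fns complex and let $c\ge1$. There are an fns complex $Y$, a simplicial map $\pi\colon Y\to\Lambda$, a finite family $(\Lambda_\omega)_{\omega\in\Omega}$ of convex subcomplexes of $Y$, and signs $\varepsilon(\omega)=\pm1$, such that:
\begin{enumerate}
\item $Y=\bigcup\Lambda_\omega$, and $\pi$ maps each $\Lambda_\omega$ isomorphically onto $\Lambda$;
\item $\Lambda_\omega\cap\Lambda_{\omega'}$ is a simplex for $\omega\ne\omega'$;
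\item for each simplex $\beta$ of $Y$, the sum of $\varepsilon(\omega)$ over all $\omega$ with $\beta\subset\Lambda_\omega$ is zero;
\item $|\Omega|\ge c\cdot\#Y$.
\end{enumerate}
\end{lem}

We call $Y$ a {\it packing} of $\Lambda$, and the $\Lambda_\omega$ its {\it members}. Note that $\dim Y=\dim\Lambda$.

\medskip
\begin{proof}
Let $(\tau_i)_{i\in I}$ list every simplex of $\Lambda$ exactly $q$ times, where $q\ge c\cdot\#\Lambda$. Take $\Xi$ from Proposition \ref{prop:js}, and let $\Omega$ be its set of chambers. For a vertex $v$ of $\Lambda$, let $\omega_v$ be the face of $\omega$ with the set of colours $J_v=\{i:v\notin\tau_i\}$. Let $Y$ be the flag complex whose vertices are the pairs $(v,\omega_v)$, where $(v,\alpha)$ and $(w,\beta)$ are adjacent iff $v,w$ are adjacent and $\alpha\cup\beta$ is a simplex of $\Xi$. Put $\pi(v,\alpha)=v$, and let $\Lambda_\omega$ be spanned by all $(v,\omega_v)$ with the given $\omega$. Since $\Xi$ is flag, the second coordinates of the vertices of any simplex of $Y$ lie in one chamber. This gives (1). If $\omega$ and $\omega'$ have different vertices of colour $i$, then $\pi(\Lambda_\omega\cap\Lambda_{\omega'})\subset\tau_i$. This gives (2).

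If $v,w$ are nonadjacent then $J_v\cup J_w=I$, so $\omega_v\cup\omega_w=\omega$. If $(u,\gamma)$ is a common neighbour of $(v,\omega_v)$ and $(w,\omega_w)$, then $\gamma\cup\omega$ is a simplex, so $\gamma\subset\omega$. Thus $\Lambda_\omega$ contains all common neighbours of any two of its nonadjacent vertices.

Suppose that $(v_j,\alpha_j)$, $1\le j\le4$, are the consecutive vertices of a square. One of $\alpha_1\cup\alpha_3$ and $\alpha_2\cup\alpha_4$ is a simplex, since otherwise a nonadjacent pair of vertices from each of them would form a square in $\Xi$. Say $\alpha_1\cup\alpha_3\subset\omega$. Then two opposite vertices of the square lie in $\Lambda_\omega$. Hence all four do, which is impossible. So $Y$ is fns and the members are convex.

Let $\beta$ be a simplex of $Y$. There are at least $q$ indices $i$ with $\pi(\beta)\subset\tau_i$. For each of them the set $\{\omega:\beta\subset\Lambda_\omega\}$ is invariant under the sign-reversing involution $s_i$. This gives (3). It also shows that this set has at least $q$ elements, whence $|\Omega|\cdot\#\Lambda\ge q\cdot\#Y$. This gives (4).
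\end{proof}

\subsection{Models and collars}\label{ss:models}

A simplicial complex is {\it ordered} if the vertices of each simplex are linearly ordered, compatibly with passing to faces. As in hyperbolization procedures, we replace simplices with standard blocks. The following two notions are defined by simultaneous induction on $d$.

\begin{defn}
A {\it system of cells up to dimension $d$} consists of contractible fns complexes $\Delta^0_*,\dots,\Delta^d_*$ such that $\dim\Delta^j_*\le j$ and $\Delta^j_*$ is a convex extension of the model $(\partial\Delta^j)_*$. The {\it model} $K_*$ of an ordered complex $K$ with $\dim K\le d$ is built skeleton by skeleton: for each $j$-simplex $\alpha$ we attach a copy $\alpha_*$ of $\Delta^j_*$ along $(\partial\alpha)_*$, using the order preserving identification of $\alpha$ with $\Delta^j$.
\end{defn}

The {\it carrier} of a vertex $x$ of $K_*$ is the smallest $\alpha$ with $x\in\alpha_*$. Adding the simplices of $K$ one at a time, and using Lemma \ref{lem:glue} and contractibility of the cells, we obtain the following.
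\begin{enumerate}
\item[(M1)] $K_*$ is fns, and $K'_*$ is convex in $K_*$ for every subcomplex $K'\subset K$.
\item[(M2)] The carriers of two adjacent vertices are nested.
\item[(M3)] There is a map $K_*\to K$ which restricts to a homotopy equivalence $K'_*\to K'$ for every subcomplex $K'$.
\end{enumerate}

Let $Z$ be an fns complex with $\dim Z\le d$. Order its barycentric subdivision $\sd Z$ by dimension. A nonempty simplex $\alpha$ of $\sd Z$ is a chain of simplices of $Z$, and we write $\min\alpha$ for the smallest of them. The {\it collar} of $Z$ is
$$N(Z)=Z\cup\bigcup_\alpha\,(\min\alpha)*\alpha_*\ \subset\ Z*(\sd Z)_*.$$

\begin{lem}\label{lem:collar}
$N(Z)$ is a convex extension of $Z$ of dimension at most $d+1$, and it contains $(\sd Z)_*$ as a full subcomplex. The inclusions of $Z$ and of $(\sd Z)_*$ in $N(Z)$ are homotopy equivalences.
\end{lem}

\begin{proof}
The dimension bound follows from $\dim\min\alpha+\dim\alpha\le d$. The neighbours in $Z$ of a vertex with carrier $\alpha$ form the simplex $\min\alpha$. By (M2), a simplex of $(\sd Z)_*$ lies in $\alpha_*$, where $\alpha$ is the largest of the carriers of its vertices. Hence $N(Z)$ is flag.

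For a nonempty simplex $\sigma$ of $Z$, the chains $\alpha$ with $\sigma\subset\min\alpha$ form a subcomplex $U(\sigma)$ of $\sd Z$, which is a cone. A square in $N(Z)$ must meet both $Z$ and $(\sd Z)_*$. It cannot have two opposite vertices in $Z$, since the neighbours in $Z$ of any other vertex form a simplex. It cannot have exactly two adjacent vertices in $Z$, since by (M2) the other two vertices have nested sets of neighbours in $Z$. If it has exactly one vertex $v$ in $Z$, then two nonadjacent vertices of $U(v)_*$ have a common neighbour in $(\sd Z)_*-U(v)_*$, contrary to (M1). So $N(Z)$ is a convex extension of $Z$.

We obtain $N(Z)$ from $Z$ by attaching the complexes $(\min\alpha)*\alpha_*$ along $(\min\alpha)*(\partial\alpha)_*$, in the order of increasing $\dim\alpha$. We obtain it from $(\sd Z)_*$ by attaching the complexes $\sigma*U(\sigma)_*$ along $\partial\sigma*U(\sigma)_*$, in the order of increasing $\dim\sigma$. Each time a contractible complex is attached along a contractible subcomplex.
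\end{proof}

\subsection{Punctured local homology}\label{ss:h}

Let $\eta,\sigma$ be simplices of a flag complex $T$. For a subcomplex $A\subset T$, divide the augmented integral chain complex of $A-\sigma$ by the span of the simplices which do not contain $\eta$. Denote the homology of the quotient by $h_j(A)=h_j^{\eta,\sigma}(A)$. It vanishes unless $\eta$ is a simplex of $A-\sigma$, in which case it equals $\widetilde H_{j-|\eta|}(\lk_A(\eta)-\sigma)$. In particular $h_j^{\emptyset,\sigma}(A)=\widetilde H_j(A-\sigma)$. For fixed $\eta,\sigma$ we have relative groups, excision, and the exact sequences of pairs, of triples and of Mayer--Vietoris. If $A$ is full then $\sigma$ may be replaced with the simplex $\sigma\cap A$ of $A$, so the following notion does not depend on an ambient complex.

\begin{defn}
An fns complex $A$ is {\it $k$-thick} if $\dim A\le k$ and $h_j^{\eta,\sigma}(A)=0$ for all $j<k$ and all simplices $\eta,\sigma$.
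\end{defn}

For a fixed $k\ge1$, we say that an fns complex $C$ is {\it built on} a full subcomplex $P$ if the vertices of $C-P$ can be added to $P$ one at a time, so that the neighbours of each of them among the vertices already present span a $(k-1)$-thick complex.

\begin{lem}\label{lem:built}
Let $C$ be built on $P$. Then $h_j(C,P)=0$ for $j<k$ and all $\eta,\sigma$. If $k\ge2$, every path in $C-\sigma$ with ends in $P-\sigma$ is homotopic, relative to its ends, to a path in $P-\sigma$.
\end{lem}

\begin{proof}
It suffices to treat the addition of one vertex $v\notin\sigma$, with $(k-1)$-thick link $E$. Then $h_j^{\eta,\sigma}(C,P)\cong h_{j-1}^{\eta\setminus\{v\},\sigma}(E)$, which is zero for $j<k$. If $k\ge2$, then $C-\sigma$ is obtained from $P-\sigma$ by coning off the connected complex $E-\sigma$.
\end{proof}

\subsection{Davis complexes with coloured walls}\label{ss:davis}

In this subsection $n\ge1$, and $L$ is an fns complex of dimension at most $n$ such that all $L-\sigma$ are $(n-1)$-connected. For $r\ge1$, let $L[r]$ be the flag complex with vertices $(v,i)$, where $v$ is a vertex of $L$ and $i$ is one of $r$ {\it colours}. Two distinct vertices are adjacent iff their first coordinates are equal or adjacent. (This is an enlargement of $L$ in the sense of \cite{imn}.) A square in $L[r]$ would project to a square in $L$, so $W=W_{L[r]}$ is word hyperbolic.

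Every full subcomplex of $L[r]$ is homotopy equivalent to its projection to $L$, since the projection followed by any section is contiguous to the identity. Consequently:
\begin{itemize}
\item[$(*)$] if a full subcomplex of $L[r]$ contains all vertices of some colour, except possibly for those in one simplex, then it is homotopy equivalent to some $L-\sigma$.
\end{itemize}

Let $X$ be the Davis complex of $W$, a CAT(0) cube complex with vertex set $W$ (see \cite{da}). Each of its walls (hyperplanes) is labelled by a vertex of $L[r]$, and so has a colour. Crossing walls have distinct adjacent labels. Hence a family of pairwise crossing walls has at most $n+1$ members of each colour.

Let $\cW(g)$ be the set of walls separating $g$ from $1$. The word length $|g|$ equals $|\cW(g)|$, and the word distance $d(g,h)$ equals $|\cW(g)\triangle\cW(h)|$. We write $g\le h$ if $\cW(g)\subset\cW(h)$. Every cube has a least and a greatest vertex, its {\it bottom} and its {\it top}. For each $g$, the generators $s$ with $|gs|<|g|$ form a simplex of $L[r]$. Two walls cross iff all four intersections of their half-spaces contain vertices. For distinct walls we write $H<H'$ if $H'\in\cW(g)$ implies $H\in\cW(g)$ for all $g$. Two walls in one set $\cW(g)$ are incomparable iff they cross. The next fact is standard.

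\begin{lem}\label{lem:grid}
If distinct walls $H,H'$ do not cross, then any two distinct walls $V,V'$ which cross both of them cross each other.
\end{lem}

\begin{proof}
Suppose not. A wall separating $H$ from $H'$ crosses $V$ and $V'$, and can replace $H'$. So we may assume that no wall separates $H$ from $H'$, and likewise that none separates $V$ from $V'$. The carriers of the four walls then intersect pairwise, so by Helly's property they share a vertex. The four walls determine a square in its link.
\end{proof}

For $g\in W$, a nonempty set of colours $\Gamma$ and a finite set of walls $\cF$, let $X(g,\Gamma,\cF)$ be the subcomplex spanned by those $h\ge g$ for which each wall in $\cW(h)\setminus\cW(g)$ has colour in $\Gamma$ or belongs to $\cF$. Its vertex set is an intersection of half-spaces, so it is convex in the CAT(0) metric, and contractible. Its {\it ascending link} at a vertex $h$ is the full subcomplex of $L[r]$ spanned by the $s$ with $|hs|>|h|$ and $hs\in X(g,\Gamma,\cF)$. By $(*)$, all ascending links are $(n-1)$-connected. The next two lemmas exploit this by Morse theory, in the manner of \cite{bb,dm}.

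\begin{lem}\label{lem:slab}
For every integer $t\ge|g|$, the subcomplex $\Phi$ of $X'=X(g,\Gamma,\cF)$ spanned by the vertices $h$ with $t\le|h|\le t+n$ is $(n-1)$-connected.
\end{lem}

\begin{proof}
Add to $\Phi$ the vertices $h$ of $X'$ with $|h|>t+n$, in the order of increasing length. Each addition cones off the $(|h|-t-1)$-skeleton of a nonempty simplex, and this skeleton is $(n-1)$-connected. Then add the vertices with $|h|<t$, in the order of decreasing length. Each addition cones off an ascending link. So the pair $(X',\Phi)$ is $n$-connected, while $X'$ is contractible.
\end{proof}

Fix a metric on the compactification $\overline X=X\cup\partial W$. The {\it shadow} of $g$ is the union of all cubes with bottom $\ge g$. Let $\delta(t)$ be the supremum of the diameters of the shadows of elements of length at least $t$. Any two vertices in the shadow of $g$ have Gromov product at least $|g|$. Hence $\delta(t)\to0$ as $t\to\infty$, by hyperbolicity. For $x\in X$, let $b(x)$ be the bottom of the smallest cube containing $x$.

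\begin{lem}\label{lem:push}
Let $Q$ be a metrizable space of dimension at most $n$, and let $f\colon Q\to X'=X(1,\Gamma,\cF)$ be continuous. There is a continuous map $f^\infty\colon Q\to\partial W$, with image in the closure of $X'$, such that $f^\infty(x)$ is within $\delta(|b(f(x))|)$ of $f(x)$ for every $x$.
\end{lem}

\begin{proof}
List the vertices of $X'$ as $g_1,g_2,\dots$ with nondecreasing lengths, and let $X'_i$ be spanned by the $g_l$ with $l\ge i$. Then $X'_i=X'_{i+1}\cup V_i$, where $V_i$ is the union of the cubes of $X'$ with bottom $g_i$. The intersection $V_i'=V_i\cap X'_{i+1}$ is homeomorphic to the ascending link at $g_i$.

Put $f_1=f$, and suppose that $f_i\colon Q\to X'_i$ is given. Since $V_i'$ is an $(n-1)$-connected compact polyhedron and $\dim Q\le n$, the restriction of $f_i$ to $f_i^{-1}(V_i')$ extends to a map $f_i^{-1}(V_i)\to V_i'$. Together with $f_i$ on the rest of $Q$, this defines $f_{i+1}\colon Q\to X'_{i+1}$. We have $b(f_{i+1}(x))\ge b(f_i(x))$. So all $f_l(x)$ with $l\ge i$ lie in the shadow of $b(f_i(x))$, an element of length at least $|g_i|$. Thus the $f_i$ converge uniformly, and the limit has the required properties.
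\end{proof}

\section{Proofs of the main theorems}\label{s:proof}

\subsection{Nerves of arbitrary homotopy type}\label{ss:homotopy}

By (M1) and (M3), part 1 of Theorem \ref{thm:main} follows from the next proposition.

\begin{prop}\label{prop:cells}
Systems of cells exist up to every dimension.
\end{prop}

\begin{proof}
Let $\Delta^0_*$ be a point and $\Delta^1_*$ a path of length 3. Let $\Delta^2_*$ be the disc of Lemma \ref{lem:disc} with $m=9$. Suppose that $k\ge3$ and that we have cells up to dimension $k-1$. The complex $S=(\partial\Delta^k)_*$ is homotopy equivalent to $S^{k-1}$, and the order of the vertices of $\Delta^k$ determines a generator $[S]$ of $H_{k-1}(S)$. We need a contractible convex extension of $S$ of dimension at most $k$.

\step{Step 1: a tube.}
Put $Z_0=S$ and $Z_{i+1}=(\sd Z_i)_*$. Let $C=N(Z_0)\cup\dots\cup N(Z_3)$ and $\Lambda=Z_4$. By Lemmas \ref{lem:glue} and \ref{lem:collar}, the {\it tube} $C$ is a convex extension of $S$ of dimension at most $k$, and the inclusions of its ends $S$ and $\Lambda$ are homotopy equivalences. Let $[\Lambda]\in H_{k-1}(\Lambda)$ be the class homologous to $[S]$ in $C$. Vertices of $Z_i$ and $Z_j$ are nonadjacent if $|i-j|\ge2$. Thus $S\sqcup\Lambda$ is full in $C$, and any two of its nonadjacent vertices with a common neighbour outside it lie in $\Lambda$.

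\step{Step 2: two packings.}
Take a packing of $\Lambda$, and let $t$ be the number of its members. By Lemma \ref{lem:pack}(3), half of the members have each sign, and $\sum\varepsilon(\omega)[\Lambda_\omega]=0$. Let $P$ be the disjoint union of $2(2^k-1)$ copies of this packing. It contains $M=t(2^k-1)$ copies of $\Lambda$ of each sign, and the signed sum of their classes is zero.

By Lemma \ref{lem:pack}(4), there is a packing $Y'$ of $P$ with at least $k!\,(\#Y'+\#S)$ members. Let $Y''$ be a copy of $Y'$, let $S_0$ be a copy of $S$, and put $Y=S_0\sqcup Y'\sqcup Y''$. Let $K$ be the cone over $\sd Y$. Colour the vertices of $\sd Y$ by dimension, give the apex the colour $k$, and order and orient the simplices by colours. The choice of $Y'$ allows us to assign to the $k$-simplices $\rho$ of $K$ distinct members $P_\rho$ of the packings $Y'$ and $Y''$, so that $P_\rho\subset Y''$ if the base of $\rho$ lies in $\sd(S_0\sqcup Y')$, and $P_\rho\subset Y'$ otherwise.

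\step{Step 3: a subdivision of $K$.}
A coloured simplex $\{a_0,\dots,a_k\}$ can be subdivided as follows, without changing its boundary. Add interior vertices $b_0,\dots,b_k$ of the respective colours, and take all simplices containing one of $a_i,b_i$ for each $i$, except the original one. (This is the Schlegel diagram of the cross-polytope.) Of the new $k$-simplices, $2^k$ have the orientation of the original one, and $2^k-1$ have the opposite orientation.

Apply this move $t$ times within each $k$-simplex $\rho$ of $K$: first to $\rho$ itself, and afterwards to simplices disjoint from $\partial\rho$. Call the resulting complex $K'$. For a $k$-simplex $e\subset\rho$ of $K'$, let $\varepsilon(e)=\pm1$ compare the orientations of $e$ and $\rho$. Each move increases the number of simplices of each sign by $2^k-1$. So $\rho$ contains $M+1$ positive and $M$ negative simplices. As $t\ge2$, we can choose a positive one, $e_\rho$, disjoint from $\partial\rho$. Match the remaining simplices $e$ bijectively with the copies $\Lambda_e$ of $\Lambda$ in $P_\rho$, preserving signs. Viewing $\rho$ as a chain in $K'$, we have
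\begin{equation}\label{eq:sum}
\rho=e_\rho+\sum_{e\ne e_\rho}\varepsilon(e)\,e,\qquad \sum_{e\neq e_\rho}\varepsilon(e)[\Lambda_e]=0\ \text{ in }H_{k-1}(Y),
\end{equation}
where $e$ runs over the $k$-simplices of $K'$ in $\rho$.

\step{Step 4: attaching the tubes.}
Let $B$ be the union of $N(Y)$ and the model of the $(k-1)$-skeleton of $K'$, glued along $(\sd Y)_*$. By (M1) and Lemmas \ref{lem:glue} and \ref{lem:collar}, it is a convex extension of $Y$. Form $T$ by attaching to $B$
\begin{itemize}
\item a cone over $(\partial e_\rho)_*$, for each $\rho$;
\item a copy of $C$, with $S$ identified with $(\partial e)_*$ and $\Lambda$ with $\Lambda_e$, for each of the other $k$-simplices $e$ of $K'$.
\end{itemize}
If $e\subset\rho$, then all neighbours of $(\partial e)_*$ in $Y$ lie in that one of $S_0,Y',Y''$ whose subdivision contains the base of $\rho$. This part does not contain $\Lambda_e$, so $(\partial e)_*\sqcup\Lambda_e$ is full in $B$.

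We apply Lemma \ref{lem:glue}, taking as the $H_i$ the complexes $\Lambda_e$ and $(\partial e_\rho)_*$. Condition (a) holds by Step 1. The $\Lambda_e$ are convex in $B$ and meet pairwise in simplices, by Lemma \ref{lem:pack} applied to the two packings. The $(\partial e_\rho)_*$ are disjoint from each other and from $N(Y)$, and they are convex by (M1). So $T$ is fns. It has dimension at most $k$. It is a convex extension of $S_0$, since no vertex of $T-B$ has a neighbour in $S_0$.

\step{Step 5: the homology of $T$.}
The complex $B$ is homotopy equivalent to the $(k-1)$-skeleton of the contractible $k$-dimensional complex $K'$. Thus $B$ is simply connected, its reduced homology is concentrated in degree $k-1$, and $\partial\colon C_k(K')\to H_{k-1}(B)$ is an isomorphism. The groups $H_j(T,B)$ vanish for $j\ne1,k$. The group $H_k(T,B)$ has one basis element for each cone and each tube, so we identify it with $C_k(K')$. The connecting homomorphism $H_k(T,B)\to H_{k-1}(B)$ sends $e_\rho$ to $\partial e_\rho$, and any other $e$ to $\partial e-[\Lambda_e]$. It therefore equals $\partial\circ(1-a)$, where the endomorphism $a$ of $C_k(K')$ is defined by
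$$a(e_\rho)=0,\qquad \partial a(e)=[\Lambda_e].$$
By Lemma \ref{lem:collar}, each $[\Lambda_e]$ is represented by a cycle in $\sd Y$. This cycle bounds in the cone $K$, so $a(e)$ is a combination of the chains $\rho$. By \eqref{eq:sum}, $a(\rho)=0$ for every $\rho$. Hence $a^2=0$, and $1-a$ is invertible over $\mathbb Z$. It follows that $H_j(T)=0$ for all $j\ge2$.

\step{Step 6: the fundamental group.}
Since $B$, $C$, $S$ and $\Lambda$ are simply connected, $\pi_1(T)$ is free, with one generator for each tube. In each tube choose an edge path $z_0,\dots,z_4$ with $z_i\in Z_i$. Join $z_1$ to $z_3$ by a shortest edge path whose interior vertices lie in $B$. As $z_2$ has no neighbours in $B$, this path and $z_2$ form an induced cycle, of length at least 5. The cycle passes once through the tube and otherwise stays in $B$, so it represents the corresponding generator. Attach a disc from Lemma \ref{lem:disc} along each of these cycles. The result is a simply connected acyclic convex extension of $S_0$ of dimension at most $k$. We take it as $\Delta^k_*$.
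\end{proof}

\subsection{Highly connected punctured nerves}\label{ss:ext}

By the Hurewicz theorem, Theorem \ref{thm:ext} follows from the next proposition.

\begin{prop}\label{prop:thick}
Every fns complex $Z$ of dimension at most $k$ has a $k$-thick convex extension $L$. If $k\ge2$, it can be chosen so that all $L-\sigma$ are simply connected.
\end{prop}

We use induction on $k$. For $k=0$ it suffices to add two isolated vertices. For the rest of this subsection let $k\ge1$, and let {\it thick} mean $(k-1)$-thick. Using the inductive hypothesis, fix a thick convex extension $E(A)$ for each isomorphism type of fns complexes $A$ of dimension at most $k-1$. We need three lemmas.

\begin{lem}\label{lem:outer}
Let $F$ be an fns complex of dimension at most $k$, and let $\Theta$ be a full subcomplex of dimension at most $k-1$. Then $F$ has a convex extension $F'$ of dimension at most $k$ which is built on the full subcomplex $P$ spanned by $\Theta$ and $F'-F$. Moreover, $\dim P\le k-1$.
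\end{lem}

\begin{proof}
Let $v_1,\dots,v_m$ be the vertices of $F-\Theta$, and put $F_0=F$. Given $F_{i-1}$, let $A_i$ be the link of $v_i$ in $F_{i-1}-\{v_1,\dots,v_{i-1}\}$. Attach the cone $v_i*E(A_i)$ along $v_i*A_i$. By Lemma \ref{lem:glue}, this gives a convex extension $F_i$ of $F_{i-1}$, of dimension at most $k$. Put $F'=F_m$.

Vertices created after the $i$th step are not adjacent to $v_i$. So the link of $v_i$ in $F'-\{v_1,\dots,v_{i-1}\}$ is $E(A_i)$, and the order $v_m,\dots,v_1$ shows that $F'$ is built on $P$. A simplex of $P$ lies either in $\Theta$ or in $E(A_i)$, where $i$ is the last step at which one of its vertices was created.
\end{proof}

\begin{lem}\label{lem:fill}
Every nonempty fns complex $\Sigma$ of dimension at most $k-1$ has a convex extension $F$ of dimension at most $k$ with the following property, for all simplices $\eta,\sigma$ of $F$:
\begin{itemize}
\item[(K)] the map $h_{k-1}(\Sigma)\to h_{k-1}(F)$ is zero and, if $k\ge2$, every loop in $\Sigma-\sigma$ is null-homotopic in $F-\sigma$.
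\end{itemize}
\end{lem}

\begin{proof}
Take a packing of $\Sigma$, identify $\Sigma$ with one member $\Sigma_{\omega_0}$, and cone off each of the other members. If $k\ge2$, attach also a disc from Lemma \ref{lem:disc} along each induced cycle in $\Sigma$ of length at least 5. By Lemmas \ref{lem:glue} and \ref{lem:pack}, the result $F_1$ is a convex extension of $\Sigma$. Let $F$ consist of two copies of $F_1$ glued along $\Sigma$. A simplex $\sigma$ of $F$ misses one of the two copies of $F_1-\Sigma$. So it suffices to prove (K) for $F_1$, assuming that $\sigma\subset\Sigma$. We may also assume that $\eta\subset\Sigma$, since otherwise $h_{k-1}(\Sigma)=0$.

Let $z$ be a cycle representing a class in $h_{k-1}(\Sigma)$. For each $\omega$ with $\eta\subset\Sigma_\omega$, let $z_\omega$ be the copy of $z$ in $\Sigma_\omega$. Its simplices contain $\eta$. They miss $\sigma$, because their images under $\pi$ miss $\pi(\sigma)$. So $z_\omega$ represents a class in $h_{k-1}(\Sigma_\omega)$. By Lemma \ref{lem:pack}(3) we have $\sum\varepsilon(\omega)z_\omega=0$. Each $z_\omega$ with $\omega\neq\omega_0$ bounds the cone over it, so $z$ bounds as well.

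A loop in $\Sigma-\sigma$ is homotopic there to a product of conjugates of induced cycles of length at least 5. These cycles bound discs in $F_1-\sigma$.
\end{proof}

Note that (K) persists in any flag complex containing $F$ as a full subcomplex.

\begin{lem}\label{lem:block}
Let $\Sigma$ be thick, and let $\Theta$ be a thick convex subcomplex of $\Sigma$. There are a convex extension $C$ of $\Sigma$ and a full subcomplex $P\subset C$ such that:
\begin{enumerate}
\item $\dim C\le k$, $\dim P\le k-1$, $\Sigma\cap P=\Theta$, and $A=\Sigma\cup P$ is full in $C$;
\item any two nonadjacent vertices of $A$ with a common neighbour in $C-A$ lie in $P$;
\item the extension $\Sigma\subset C$ has property {\rm(K)};
\item $C$ is built on $P$, and $h_j(C,A)=0$ for $j<k$ and all $\eta,\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_0=F$ be given by Lemma \ref{lem:fill}. For $i=0,1,2$, apply Lemma \ref{lem:outer} to $(P_i,\Theta)$, obtaining $P_i'$ built on $P_{i+1}$. Put $C=P_0'\cup P_1'\cup P_2'$ and $P=P_3$. Then $C$ is a convex extension of $F$, which gives (3). There are no edges between $P_i-\Theta$ and $P_j-\Theta$ when $|i-j|\ge2$. This gives (1), and shows that $C$ is built on $P$.

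A vertex $x$ of $C-A$ lies in $P_i-\Theta$ for some $i\le2$. If $i\le1$, its neighbours in $A$ lie in $\Sigma$, and so they form a simplex. If $i=2$, they lie in $P$. This gives (2).

Finally, let $j<k$, and consider the exact sequence
$$h_j(C,P)\to h_j(C,A)\to h_{j-1}(A,P)\cong h_{j-1}(\Sigma,\Theta).$$
The first group vanishes by Lemma \ref{lem:built}. The last one vanishes because $h_{j-1}(\Sigma)=0$ and $h_{j-2}(\Theta)=0$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:thick}:}
In Steps 1--4 we assume that $\dim Z\le k-1$. Fix the thick complex $\Theta=E(\emptyset)$, and let $d$ be $k$ plus the number of its vertices.

\step{Step 1: extensions made of small pieces.}
Let $Y$ be any fns complex of dimension at most $k-1$. Let $\mathcal D$ be a family of sets of at most $d$ vertices of $Y$, closed under taking subsets and containing all simplices of $Y$. We enlarge $Y$ by treating the sets $D\in\mathcal D$ in the order of increasing size. Take the full subcomplex $A$ spanned by $D$ and by the vertices created for the proper subsets of $D$, and attach $\Sigma^D=E(A)$ along $A$. The result $B=\bigcup\Sigma^D$ is a convex extension of $Y$. By construction:
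\begin{enumerate}
\item[(B1)] each $\Sigma^D$ is thick and full in $B$, and $\Sigma^D\cap\Sigma^{D'}=\Sigma^{D\cap D'}$;
\item[(B2)] the vertex set of $\Sigma^D\cap Y$ is $D$, and all neighbours in $Y$ of vertices of $\Sigma^D-Y$ lie in $D$;
\item[(B3)] $\Sigma^D$ has at most $b$ vertices, where $b$ does not depend on $Y$ or $\mathcal D$.
\end{enumerate}
Here (B3) follows by induction on $|D|\le d$, since there are only finitely many complexes with a given number of vertices.

Fix $\eta,\sigma$, and let $U=\Sigma^{D_1}\cup\dots\cup\Sigma^{D_p}$ with $p\ge1$. We claim that
\begin{enumerate}
\item[(B4)] $h_j(U)=0$ for $j<k-1$, and $h_{k-1}(U)$ is generated by the images of the $h_{k-1}(\Sigma^{D_i})$; if $k\ge2$, then $U-\sigma$ is connected and $\pi_1(U-\sigma)$ is generated by the images of the $\pi_1(\Sigma^{D_i}-\sigma)$.
\end{enumerate}
The base point is taken in $\Sigma^\emptyset-\sigma$. By (B1), the last piece meets the union of the others in a union of $p-1$ pieces. So (B4) follows by induction on $p$ from the theorems of Mayer--Vietoris and van Kampen.

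\step{Step 2: the choice of $Y$ and $\mathcal D$.}
Up to isomorphism, there are finitely many embeddings of $\Theta$ as a convex subcomplex in a thick complex $\Sigma$ with at most $b$ vertices. For each of them fix $C$ and $P$ as in Lemma \ref{lem:block}. Then $\Theta$ is convex in $C$, and hence in $P$. Glue all these complexes $P$ along $\Theta$. We obtain an fns complex $\widehat P$ of dimension at most $k-1$, in which each $P$ is convex.

By Lemma \ref{lem:pack}(4), there is a packing $Y'$ of $\widehat P$ with at least $\#Y'+\#Z$ members. Let $Y''$ be a copy of $Y'$, and put $Y=Z\sqcup Y'\sqcup Y''$. Assign to the nonempty simplices $\tau$ of $Y$ distinct members $\widehat P_\tau$ of the two packings, with $\widehat P_\tau\subset Y''$ if $\tau\subset Z\sqcup Y'$, and $\widehat P_\tau\subset Y'$ otherwise. Let $\Theta_\tau$ be the copy of $\Theta$ in $\widehat P_\tau$, and let $D_\tau$ consist of the vertices of $\tau$ and of $\Theta_\tau$. Apply Step 1 to the family of all subsets of the sets $D_\tau$, and write $\Sigma_\tau=\Sigma^{D_\tau}$. Then $B=\bigcup\Sigma_\tau$.

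\step{Step 3: attaching the fillings.}
The complex $\Sigma_\tau\cap Y=\tau\sqcup\Theta_\tau$ is convex in $\Sigma_\tau$, and hence so is $\Theta_\tau$. By (B3), the embedding $\Theta\cong\Theta_\tau\subset\Sigma_\tau$ is one of those listed in Step 2. Let $C_\tau$ be a copy of the corresponding complex $C$, and let $P_\tau\subset\widehat P_\tau$ be the copy of the corresponding complex $P$. By (B2) and the choice of $\widehat P_\tau$, we have $\Sigma_\tau\cap P_\tau=\Theta_\tau$, and there are no edges between $\Sigma_\tau-\Theta_\tau$ and $P_\tau-\Theta_\tau$. Thus $A_\tau=\Sigma_\tau\cup P_\tau$ is a full subcomplex of $B$, isomorphic to the subcomplex $A$ of $C_\tau$.

Attach each $C_\tau$ to $B$ along $A_\tau$, and call the result $T$. The $P_\tau$ are convex in $B$ and meet pairwise in simplices. So $T$ is fns, by Lemma \ref{lem:block}(2) and Lemma \ref{lem:glue} with $H_\tau=P_\tau$. It is a convex extension of $Z$, because $Z$ is convex in $B$ and $A_\tau\cap Z\subset\tau$.

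\step{Step 4: $T$ has the required properties.}
Clearly $\dim T\le k$. Fix simplices $\eta,\sigma$ of $T$. For $j<k$ we have $h_j(T,B)=\bigoplus h_j(C_\tau,A_\tau)=0$, so $h_j(B)\to h_j(T)$ is onto. By (B4), $h_j(B)=0$ for $j<k-1$, and $h_{k-1}(B)$ is generated by the images of the $h_{k-1}(\Sigma_\tau)$. These vanish in $h_{k-1}(T)$ by (K). So $T$ is $k$-thick.

Let $k\ge2$. An edge loop in $T-\sigma$ based in $B-\sigma$ consists of paths in $B-\sigma$ and of paths in the complexes $C_\tau-\sigma$ with ends in $A_\tau-\sigma$. The complex $\Sigma_\tau-\sigma$ is connected and contains $\Theta_\tau-\sigma\neq\emptyset$. So such ends can be joined to $P_\tau-\sigma$ within $A_\tau-\sigma$. By Lemma \ref{lem:built}, the loop is then homotopic to a loop in $B-\sigma$. By (B4) and (K), it is null-homotopic in $T-\sigma$.

\step{Step 5: the case $\dim Z=k$.}
By Lemma \ref{lem:outer}, applied to $Z$ and its empty subcomplex, $Z$ has a convex extension $Z'$ which is built on a complex $P$ of dimension at most $k-1$. Let $T$ be the extension of $P$ given by Steps 1--4, and put $L=Z'\cup_PT$. By Lemma \ref{lem:glue}, $L$ is a convex extension of $Z'$, and so of $Z$. It has dimension at most $k$ and is built on $T$. By Lemma \ref{lem:built}, it inherits the required properties from $T$.\qed

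\subsection{Quasi-isometric embeddings}\label{ss:qi}

We return to the notation of Subsection \ref{ss:davis}. By a theorem of Bonk and Schramm \cite{bs}, every word hyperbolic group, with suitably rescaled word metric, embeds in some $\mathbb H^{n+1}$ with bounded additive distortion. So part 2 of Theorem \ref{thm:main} follows from Theorem \ref{thm:ext} and the next proposition. The colouring of nets at all scales in its proof is borrowed from Assouad's embedding theorem \cite{as}.

\begin{prop}\label{prop:qi}
For some $r\ge2$ there are a constant $\kappa>0$ and a map $f\colon\mathbb H^{n+1}\to W_{L[r]}$ such that $|d(f(x),f(y))-\kappa\, d(x,y)|$ is bounded.
\end{prop}

\begin{proof}
Put
$$w=(2n+1)(n+1),\qquad c=5n^2,\qquad p=c+3n+2,\qquad R=2n+(p+3)w.$$
An integer $\lambda\ge2$, depending only on $L$ and $n$, will be chosen in Step 1. We take $\mathbb Z/3\times(\mathbb Z/10\lambda)^n$ as the set of colours, so that $r=3(10\lambda)^n$. Triangulate $X$ by the chains $g_0<\dots<g_l$ of vertices of its cubes. Let $X_j$ be the subcomplex spanned by the $h$ with $jR\le|h|\le jR+n$. It has dimension at most $n$.

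Equip $Q=[0,1]^n$ with the maximum norm. Let $Q_j$ be its triangulation by the hyperplanes on which some $x_a$ or $x_a-x_b$ belongs to $\lambda^{-j}\mathbb Z$. Its vertex set is $Q\cap\lambda^{-j}\mathbb Z^n$, and $Q_{j+1}$ subdivides $Q_j$. Give a vertex $u$ of $Q_j$ the colour $(j\bmod 3,\ \lambda^ju\bmod 10\lambda)$. For a simplex $\alpha$ of $Q_j$, let $\Gamma(\alpha)$ be the set of colours of its vertices.

\step{Step 1: simplicial maps $f_j\colon Q_j\to X_j$.}
Let $f_0$ be constant, equal to $1$. Suppose that $f_j$ is given. For a nonempty simplex $\alpha$ of $Q_j$, let $g(\alpha)$ and $g'(\alpha)$ be the least and the greatest vertex of $f_j(\alpha)$. The set $\cF(\alpha)=\cW(g'(\alpha))\setminus\cW(g(\alpha))$ has at most $n$ elements. Put
$$\Phi(\alpha)=X\big(g(\alpha),\Gamma(\alpha),\cF(\alpha)\big)\cap X_{j+1}.$$
This complex is $(n-1)$-connected, by Lemma \ref{lem:slab}. If $\beta\subset\alpha$, then $\cF(\alpha)$ contains both $\cF(\beta)$ and $\cW(g(\beta))\setminus\cW(g(\alpha))$, so $\Phi(\beta)\subset\Phi(\alpha)$. Every vertex of $\Phi(\alpha)$ is the product of $g(\alpha)$ and a word of length at most $R+n$, whose letters have colours in a fixed set of size at most $2n+1$. So the number of vertices of $\Phi(\alpha)$ is bounded by a constant $\nu$ depending only on $L$ and $n$. In particular, $\nu$ does not depend on $\lambda$.

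By induction on skeleta we construct a map $\psi\colon Q\to X_{j+1}$ with $\psi(\alpha)\subset\Phi(\alpha)$ for all $\alpha$. To do this uniformly, identify each $\alpha$ with a standard simplex, and each $\Phi(\alpha)$ with a subcomplex of the simplex on $\nu$ vertices. Choose once and for all a solution of every extension problem of this standard form. By induction on $\dim\alpha$, the restrictions $\psi|_\alpha$ then belong to a finite list of maps, which depends only on $n$ and $\nu$.

By uniform continuity of these maps, we can choose $\lambda$, depending only on $n$ and $\nu$, so that each barycentric coordinate of $\psi$ varies by less than $1/(n+1)$ on each simplex of $Q_{j+1}$. For a vertex $u$ of $Q_{j+1}$, let $f_{j+1}(u)$ be a vertex at which $\psi(u)$ has barycentric coordinate at least $1/(n+1)$. This defines a simplicial approximation $f_{j+1}$ of $\psi$. In particular, $f_{j+1}(\alpha)\subset\Phi(\alpha)$ for every simplex $\alpha$ of $Q_j$.

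\step{Step 2: rays.}
For $x\in Q$, let $\alpha$ be the smallest simplex of $Q_j$ containing $x$, and put $g_j(x)=g(\alpha)$ and $\Gamma_j(x)=\Gamma(\alpha)$. Then $g_{j+1}(x)\in\Phi(\alpha)$, so $g_0(x)\le g_1(x)\le\cdots$. Put
$$\cW_j(x)=\cW(g_{j+1}(x))\setminus\cW(g_j(x)),\qquad \cW_\infty(x)=\bigcup_j\cW_j(x).$$
We record two facts.
\begin{enumerate}
\item[(a)] $\cW_j(x)$ has at least $R-n$ walls, and all but at most $n$ of them have colours in $\Gamma_j(x)$. A family of pairwise crossing walls in $\cW_j(x)$ has at most $w$ members.
\item[(b)] If $|x-y|<3\lambda^{-j}$, then $d(g_j(x),g_j(y))\le c$.
\end{enumerate}
The last assertion of (a) holds because at most $2n+1$ colours occur. For (b), note that $g_j(x)$ and $g_j(y)$ are images of vertices of $Q_j$ joined by a path of at most $5n$ edges, and that the images of the ends of an edge are at distance at most $n$.

\step{Step 3: divergence of rays.}
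Let $x\ne y$, and define $j=j(x,y)\ge1$ by $3\lambda^{-j}\le|x-y|<3\lambda^{1-j}$. We show that
\begin{equation}\label{eq:div}
|\cW_\infty(x)\cap\cW_\infty(y)|\le(j+1)R+n+r(n+1).
\end{equation}
Vertices of simplices of $Q_j$ containing $x$ and $y$, respectively, are at distance at least $\lambda^{-j}$ and less than $(3\lambda+2)\lambda^{-j}$. So they have different colours. Thus $\Gamma_j(x)$ is disjoint from $\Gamma_j(y)$, and clearly also from $\Gamma_{j-1}(y)$ and $\Gamma_{j+1}(y)$. By (a) and Dilworth's theorem, $\cW_j(x)$ contains a chain $H_1<\dots<H_{p+1}$ of walls with colours in $\Gamma_j(x)$.

\medskip\noindent{\bf Claim.} {\it $H_p\notin\cW_\infty(y)$.}

\medskip\noindent{\bf Proof of Claim:}
Otherwise $H_1,\dots,H_p$ all belong to $\cW_\infty(y)$. None of them lies in $\cW(g_{j-1}(x))$, so by (b) at most $c$ of them lie in $\cW(g_{j-1}(y))$. By (a), at most $3n$ of them lie in
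$$\mathcal V=\cW_{j-1}(y)\cup\cW_j(y)\cup\cW_{j+1}(y).$$
Hence two of them, $H$ and $H'$, lie outside $\cW(g_{j+2}(y))$. Every wall $V\in\mathcal V\setminus\cW(g_{j+1}(x))$ crosses both $H$ and $H'$. Indeed, the four intersections of half-spaces contain $1$, $g_{j+1}(x)$, $g_{j+2}(y)$ and $g_i(y)$ for large $i$. By Lemma \ref{lem:grid} these walls $V$ cross pairwise, so by (a) there are at most $3w$ of them. The other walls of $\mathcal V$ separate $g_{j-1}(y)$ from $g_{j+1}(x)$, so there are at most $c+2R+n$ of them. Since $|\mathcal V|\ge3R-n$, we get $R\le c+2n+3w$. This contradicts the choice of $R$, and proves the claim.

\medskip
Thus neither $H_p$ nor $H_{p+1}$ belongs to $\cW_\infty(y)$. A wall in $\cW_\infty(x)\cap\cW_\infty(y)$ which is not in $\cW(g_{j+1}(x))$ crosses both of them, as witnessed by $1$, $g_{j+1}(x)$, $g_i(y)$ and $g_i(x)$ for large $i$. By Lemma \ref{lem:grid} such walls cross pairwise, so there are at most $r(n+1)$ of them. This proves \eqref{eq:div}.

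\step{Step 4: conclusion.}
Let $x,y\in Q$ and $i,l\ge0$. Put $m=\min(i,l,j(x,y))$, where $j(x,x)=\infty$. Then
$$|\cW(g_i(x))\cap\cW(g_l(y))|=mR+O(1),$$
with an error bounded independently of $x,y,i,l$. The upper bound follows from \eqref{eq:div} and the lengths of $g_i(x)$ and $g_l(y)$. The lower bound follows from (b), applied at the level $\min(i,l,j(x,y)-1)$. Hence
$$d(g_i(x),g_l(y))=(i+l-2m)R+O(1).$$
In the upper half-space model of $\mathbb H^{n+1}$, the distance between $(x,\lambda^{-i})$ and $(y,\lambda^{-l})$ is $(i+l-2m)\log\lambda+O(1)$. Send $(x,t)$ to $g_i(x)$ for $\lambda^{-i-1}<t\le\lambda^{-i}$. This map has the required property on $Q\times(0,1]$, with $\kappa=R/\log\lambda$.

The set $Q\times(0,1]$ contains arbitrarily large hyperbolic balls. So we obtain such maps, with the same constants, on all balls about a fixed point of $\mathbb H^{n+1}$. After translations in $W$, they send this point to $1$. Since balls in $W$ are finite, these maps have a cluster point in the topology of pointwise convergence. It is the required map $f$.
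\end{proof}

\subsection{Menger compactum boundary}\label{ss:menger}

By Bestvina's theorem \cite{be}, a compact metrizable space is homeomorphic to $\mu^n$ iff it is $n$-dimensional, $(n-1)$-connected, locally $(n-1)$-connected, and has the {\it disjoint $n$-discs property}. The last condition says that any two maps of the $n$-disc into the space can be approximated arbitrarily well by maps with disjoint images. We keep the notation of Subsection \ref{ss:davis}. The following proposition is the counterpart for our nerves of the theorem of \cite{do} on right-angled hyperbolic buildings.

\begin{prop}\label{prop:menger}
For every $r\ge2$, the boundary of $W=W_{L[r]}$ is homeomorphic to $\mu^n$.
\end{prop}

\begin{proof}
The complex $L$ is not a simplex, since all $L-\sigma$ are nonempty. So $W$ is infinite. By the results of Davis (Corollary 8.5.5 in \cite{da}) and of Bestvina and Mess \cite{bm}, combined as in \cite{dks}, $\dim\partial W$ is the largest degree in which some $L[r]-\sigma$ has nonzero reduced cohomology. By $(*)$, each $L[r]-\sigma$ is homotopy equivalent to an $(n-1)$-connected complex of dimension at most $n$. So the only possible degree is $n$, and $\dim\partial W=n$.

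Recall that the compactification $\overline X$ of the CAT(0) complex $X$ is an absolute retract. Geodesic contraction towards $1$ gives a homotopy $\varphi_t\colon\overline X\to\overline X$ with $\varphi_0=\mathrm{id}$ and $\varphi_t(\overline X)\subset X$ for $t>0$ (see Appendix I in \cite{da}).

Let $f\colon S^j\to\partial W$ be a map, with $j<n$. Extend it to $F\colon D^{j+1}\to\overline X$, and put $F'(x)=\varphi_{t(1-|x|)}(F(x))$ for a small $t>0$. Then $F'$ maps the open disc into $X$. Apply Lemma \ref{lem:push} to the open disc, with $\Gamma$ the set of all colours. As $x$ approaches $S^j$, we have $|b(F'(x))|\to\infty$. So the resulting map, together with $f$, is a continuous map $D^{j+1}\to\partial W$. Thus $\partial W$ is $(n-1)$-connected.

If the image of $f$ is sufficiently close to a point $\xi\in\partial W$, then by local contractibility of $\overline X$ we can keep the image of $F'$ in any prescribed neighbourhood of $\xi$. Then $|b(F'(x))|$ is uniformly large, so the extension of $f$ also stays close to $\xi$. Thus $\partial W$ is locally $(n-1)$-connected.

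Finally, let $f_1,f_2\colon D^n\to\partial W$ be maps, and let $t>0$. The images of $\varphi_tf_1$ and $\varphi_tf_2$ lie in a finite subcomplex of $X$. Let $\cF$ be the union of the sets $\cW(g)$ over its vertices $g$, and choose two distinct colours $i_1,i_2$. For $a=1,2$, apply Lemma \ref{lem:push} to $\varphi_tf_a$, viewed as a map into $X(1,\{i_a\},\cF)$. The resulting maps converge uniformly to $f_1$ and $f_2$ as $t\to0$. A common point of their images would be the endpoint of a geodesic ray from $1$ contained in both of the CAT(0)-convex subcomplexes $X(1,\{i_a\},\cF)$. But every vertex $h$ in their intersection has $\cW(h)\subset\cF$, so the intersection is finite. Hence the images are disjoint.
\end{proof}

It remains to deduce part 3 of Theorem \ref{thm:main}. Let $Z$ be the nerve of the given group. Take $L\supset Z$ from Theorem \ref{thm:ext} and $r$ from Proposition \ref{prop:qi}. The vertices of any one colour span a copy of $L$ in $L[r]$, so $W_Z$ is a special subgroup of $W=W_{L[r]}$. By Propositions \ref{prop:qi} and \ref{prop:menger}, the group $W$ has the required properties.\qed

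\end{document}
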